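\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\DeclareMathOperator{\GA}{GA}
\DeclareMathOperator{\TA}{TA}
\DeclareMathOperator{\SL}{SL}

\title{The tame automorphism group is not closed\\ in any dimension greater than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Edo and Poloni asked whether the tame automorphisms of affine $n$-space form a closed subgroup of the ind-group of all polynomial automorphisms, and showed that they do not for $\IC^3$. We settle the question for every $n\geq 3$ and in every characteristic, by constructing families of tame automorphisms of length at most three with a wild limit. We also show that such families on $\IC^3$ can have tame limits of arbitrarily large length, which answers a question of Edo.
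\end{abstract}

\section{Introduction}

For a commutative ring $S$, let $\GA_n(S)$ be the group of polynomial automorphisms of affine $n$-space over $S$. Its elements are the tuples $F=(f_1,\ldots,f_n)$ that generate $S[x_1,\ldots,x_n]$, and $G\circ F=(g_1(F),\ldots,g_n(F))$. We call $F$ \emph{triangular} if $f_i\in S^*x_i+S[x_{i+1},\ldots,x_n]$ for all $i$, and \emph{elementary} if it adds to one variable a polynomial in the others. The affine and triangular automorphisms generate the \emph{tame} subgroup $\TA_n(S)$, and all other automorphisms are \emph{wild}. The \emph{length} of a tame automorphism is the least number of triangular factors needed to write it as a product of affine and triangular ones.

Throughout, $k$ is a field. When $k$ is algebraically closed, $\GA_n(k)$ is an ind-group in the sense of Shafarevich (see \cite{FK}). A subset is closed if its intersection with each set of automorphisms of bounded degree is Zariski closed. Edo and Poloni \cite{EP} posed the following question for $k=\IC$.

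\begin{question}\label{q:closed}
Let $n\geq 3$. Is $\TA_n(k)$ closed in $\GA_n(k)$?
\end{question}

In the plane every automorphism is tame, by the theorem of Jung and van der Kulk, and a limit is never more complicated than the family it comes from. In dimension three this fails.

\begin{theorem}[Furter \cite{Furter02}]
The length is lower semicontinuous on $\GA_2(\IC)$.
\end{theorem}

\begin{theorem}[Edo--Poloni \cite{EP}]
Some wild automorphism of $\IC^3$ is a limit of tame automorphisms of length three. In particular, $\TA_3(\IC)$ is not closed.
\end{theorem}

Kuroda \cite{Kuroda14} generalized the example. Both papers detect wildness with the theory of Shestakov and Umirbaev \cite{SU}, which is specific to three variables and was extended to characteristic $p\geq 7$ only recently \cite{Kuroda26}. The examples give no information for $n\geq 4$, because they become tame when a variable is added \cite{Smith}. In that range even the existence of wild automorphisms is listed as open in \cite{Kuroda26}.

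Since the limit of Edo and Poloni is wild, their theorem also leaves open whether Furter's theorem survives inside the tame group. This was asked by Edo (see the end of \cite{Kuroda14}).

\begin{question}\label{q:length}
Can a family of tame automorphisms of $\IC^3$ of length at most $l$ have a tame limit of length greater than $l$?
\end{question}

In the same place Kuroda announces, without proof, an example in four variables where the length jumps from three to four.

We answer both questions. The results are stated in Section \ref{sec:results}. They rest on a criterion for wildness in any number of variables, proved in Section \ref{sec:proof} without Shestakov--Umirbaev theory. The degenerations are constructed in Section \ref{sec:applications}. We do not decide whether the Nagata automorphism itself lies in the closure of $\TA_3(\IC)$, which is a further question of \cite{EP}.

\subsection{A larger group}

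Our limits will avoid a group containing $\TA_n(k)$. Let
\[
\mathcal P_n=\bigl\{G\in\GA_n(k)\ \big|\ g_1\in k^*x_1+k[x_2,\ldots,x_n],\ \ k[g_2,\ldots,g_n]=k[x_2,\ldots,x_n]\bigr\},
\]
and let $\Gamma_n(k)$ be the group generated by $\mathcal P_n$ and the permutations of the variables. By the Bruhat decomposition, every affine automorphism has the form
\begin{equation}\label{eq:bruhat}
\tau\circ\pi\circ\tau'\qquad\text{with $\tau,\tau'$ triangular and $\pi$ a permutation.}
\end{equation}
Hence $\Gamma_n(k)$ contains $\TA_n(k)$. It also contains all automorphisms in $n-1$ variables, tame or not.

\subsection{Main results}\label{sec:results}

For $\sigma\in\GA_n(k[t])$ and $\lambda\in k$, write $\sigma_\lambda\in\GA_n(k)$ for the specialization at $t=\lambda$.

\begin{theorem}\label{thm:main}
Let $k$ be any field and $n\geq 3$. There exists $\sigma\in\GA_n(k[t])$ such that
\begin{enumerate}
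\item $\sigma_\lambda$ is tame of length at most three for all $\lambda\neq 0$; and
\item the second component of $\sigma_0$ is not a component of any element of $\Gamma_n(k)$.
\end{enumerate}
\end{theorem}

The map $\lambda\mapsto\sigma_\lambda$ is a morphism from the line to a set of automorphisms of bounded degree. So we obtain the answer to Question \ref{q:closed}.

\begin{corollary}
Let $k$ be algebraically closed and $n\geq 3$. Then $\TA_n(k)$ is not closed in $\GA_n(k)$, and neither is any group between $\TA_n(k)$ and $\Gamma_n(k)$.
\end{corollary}

The answer to Question \ref{q:length} is yes, and there is no bound on the jump.

\begin{theorem}\label{thm:length}
For every integer $l$ there exists $\sigma\in\GA_3(\IC[t])$ such that $\sigma_\lambda$ is tame of length at most three for all $\lambda\neq0$, while $\sigma_0$ is tame of length greater than $l$.
\end{theorem}

To state the criterion, put $m=n-2\geq 1$, rename the variables $x,y,z_1,\ldots,z_m$ in this order, and set
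\[
R=k[z_1,\ldots,z_m],\qquad B=R[x,y].
\]
Given a grading of $B$, the \emph{leading form} $\bar f$ of a nonzero $f\in B$ is its homogeneous part of highest degree.

\begin{theorem}\label{thm:criterion}
Grade $B$ by $\deg x=2$, $\deg y=1$ and $\deg z_i=0$. Let $Q=\alpha x+y^2$, where $\alpha\in R$ is a nonzero multiple of $z_1\cdots z_m$. If $F\in\GA_n(k)$ has a component whose leading form is divisible by $z_1\cdots z_mQ$, then $F\notin\Gamma_n(k)$.
\end{theorem}

For instance, when $m=1$ this applies to the component $y+z(zx+y^2)$ of the Nagata automorphism.

\subsection{Cancellation of poles}

All our families have the shape $\sigma=\tau^{-1}\circ\rho\circ\tau$, where $\tau$ is triangular and $\rho$ is elementary over $k[t,t^{-1}]$. An elementary automorphism is conjugate to a triangular one by a permutation, so $\sigma_\lambda$ has length at most three for $\lambda\neq0$. The factors are chosen so that the poles at $t=0$ cancel in the product. In three variables this construction is due to Edo and Poloni \cite{EP}, and Kuroda \cite{Kuroda14} explained it by means of triangular derivations. For the same technique in the plane, see \cite{LPS}.

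\begin{example}
Work over $\IC$ with variables $x,y,z,w$, and let
\[
\tau=(t^2x+3tyz+2wz^3,\ ty+wz^2,\ z,\ w),\qquad \rho=\Bigl(x,\ y,\ z+\frac{wx^2-4y^3}{t},\ w\Bigr).
\]
Then $\sigma=\tau^{-1}\circ\rho\circ\tau$ has coefficients in $\IC[t]$, and
\[
\sigma_0=(x-3yh+3zwh^2,\ y-2zwh,\ z,\ w),\qquad h=z^2w\,(4zwx-3y^2).
\]
Theorem \ref{thm:criterion} with $\alpha=-\frac43zw$ shows that $\sigma_0$ is wild. Setting $w=1$ gives the example of \cite{EP}, up to scaling.
\end{example}

\section{Proof of Theorem \ref{thm:criterion}}\label{sec:proof}

Until Section \ref{sec:criterion} we allow any grading of $B$ in which $x,y$ have positive integer degrees and the $z_i$ have degree zero. The essential feature of such a grading is that
\begin{equation}\label{eq:exact}
\bar f\in R\quad\Longrightarrow\quad f\in R.
\end{equation}

To treat all characteristics at once, we use actions of the additive group rather than derivations. An \emph{exponential map} is a $k$-algebra homomorphism $\varepsilon=\varepsilon_s:B\to B[s]$ with $\varepsilon_0=\mathrm{id}$ and $\varepsilon_s\varepsilon_{s'}=\varepsilon_{s+s'}$. In such formulas the maps are extended to $B[s,s']$ by fixing $s$ and $s'$. Two exponential maps $\varepsilon,\eta$ \emph{commute} if $\varepsilon_s\eta_{s'}=\eta_{s'}\varepsilon_s$.

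We use the following standard facts about the ring of invariants $B^\varepsilon=\{f\in B\mid\varepsilon(f)=f\}$ of a nontrivial exponential map (see \cite{CML}). It has transcendence degree $n-1$ over $k$, and it is algebraically closed in $B$. It is also \emph{factorially closed}: every divisor of a nonzero invariant is invariant.

The construction in the next lemma is that of Derksen, Hadas and Makar-Limanov \cite{DHM}. We include a proof because we need its compatibility with commutation.

\begin{lemma}\label{lem:leading}
To each nontrivial exponential map $\varepsilon$ one can attach a nontrivial exponential map $\bar\varepsilon$ such that
\begin{enumerate}
\item $B^{\bar\varepsilon}$ is a graded subring containing $\bar f$ for every nonzero $f\in B^\varepsilon$;
\item $B^{\bar\varepsilon}$ is unchanged if $\varepsilon_s$ is replaced by $\varepsilon_{cs}$ with $c\in k^*$; and
\item if $\varepsilon$ and $\eta$ commute, then so do $\bar\varepsilon$ and $\bar\eta$.
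\end{enumerate}
\end{lemma}

\begin{proof}
For each variable $v$ write $\varepsilon(v)=v+\sum_{j\geq1}v_js^j$. Let $\delta$ be the maximum of $(\deg v_j-\deg v)/j$ over all $v$ and $j$ with $v_j\neq0$, and give $s$ the rational degree $-\delta$. Then $\deg\varepsilon(v)=\deg v$ for each variable, so $\varepsilon$ does not increase degrees. Let $\bar\varepsilon$ be the associated graded homomorphism. Thus $\bar\varepsilon(\bar f)$ is the part of $\varepsilon(f)$ of degree $\deg f$.

We have $\bar\varepsilon_0=\mathrm{id}$, and $\bar\varepsilon$ is nontrivial by the choice of $\delta$. Passing to associated graded homomorphisms respects composition. Giving $s$ and $s'$ the same degree, we get $\bar\varepsilon_s\bar\varepsilon_{s'}=\bar\varepsilon_{s+s'}$. Giving them the degrees attached to $\varepsilon$ and $\eta$, we get (3). Statements (1) and (2) follow from the definition.
\end{proof}

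Now let $F=(f_1,\ldots,f_n)\in\GA_n(k)$. Let $\varepsilon^{(i)}$ be the exponential map that sends $f_i$ to $f_i+s$ and fixes the other components, and put
\[
K_i(F)=B^{\bar\varepsilon^{(i)}}\qquad(1\leq i\leq n).
\]
In characteristic zero this is the kernel of the leading part of $\partial/\partial f_i$. Such leading parts were used by Bonnet and V\'en\'ereau \cite{BV} to study relations among the $\bar f_j$. We will follow the rings $K_i$ along a factorization of an automorphism.

\begin{lemma}\label{lem:K}
Let $F\in\GA_n(k)$.
\begin{enumerate}
\item If $i\neq j$, then $\bar f_j\in K_i(F)$ and $\bar\varepsilon^{(j)}(K_i(F))\subset K_i(F)[s]$.
\item Permuting the components of $F$ permutes the rings $K_i(F)$.
\item If $G\in\mathcal P_n$, then $K_1(G\circ F)=K_1(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\varepsilon^{(i)}$ fixes $f_j$ and commutes with $\varepsilon^{(j)}$, so (1) follows from Lemma \ref{lem:leading}. Statement (2) is clear. In (3), the first component of $G\circ F$ lies in $cf_1+k[f_2,\ldots,f_n]$ for some $c\in k^*$, and the other components generate $k[f_2,\ldots,f_n]$. So the first exponential map of $G\circ F$ is $\varepsilon^{(1)}_{s/c}$, and Lemma \ref{lem:leading}(2) applies.
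\end{proof}

\subsection{An intermediate theorem}

The following statement is used for both of our main results.

\begin{theorem}\label{thm:intermediate}
Let $F\in\GA_n(k)$. If $K_i(F)$ and $K_j(F)$ are distinct and both contain $R$, then $\bar f_i$ and $\bar f_j$ have positive degree, and $B=R[\bar f_i,\bar f_j]$.
\end{theorem}

\begin{proof}
Write $K_i=K_i(F)$. If $K_i\cap K_j$ had transcendence degree $n-1$, then $K_i$ and $K_j$ would both equal its algebraic closure in $B$. So $K_i\cap K_j$ is algebraic over $R$, which gives
\[
K_i\cap K_j=R.
\]
For $l\notin\{i,j\}$, Lemma \ref{lem:K}(1) now gives $\bar f_l\in R$, and therefore $f_l\in R$ by \eqref{eq:exact}. These $n-2$ components generate a subring of $R$ which is algebraically closed in $B$ and has the same transcendence degree as $R$. Hence they generate $R$. It follows that $B=R[f_i,f_j]$, and that $f_i,f_j\notin R$ have positive degree.

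The element $\bar f_j\in K_i\setminus R$ is transcendental over $R$. The element $\bar f_i\in K_j\setminus R$ does not lie in $K_i$, so it is transcendental over $K_i$. Thus $\bar f_i$ and $\bar f_j$ are algebraically independent over $R$. Consequently the terms of highest degree in a nonzero sum $\sum c_{ab}f_i^af_j^b$ with $c_{ab}\in R$ cannot cancel, and the leading form of the sum lies in $R[\bar f_i,\bar f_j]$. Applying this to the homogeneous elements $x$ and $y$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}\label{sec:criterion}

We now use the grading and the polynomial $Q=\alpha x+y^2$ of Theorem \ref{thm:criterion}, and set $N=R[Q]$.

\begin{lemma}\label{lem:N}\mbox{}
\begin{enumerate}
\item The ring $N$ is algebraically closed in $B$.
\item There is no $f\in B$ with $B=N[f]$.
\item If an exponential map $\eta$ satisfies $\eta(N)\subset N[s]$, then $R\subset B^\eta$.
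\end{enumerate}
\end{lemma}

\begin{proof}
Since $Q$ is monic and quadratic in $y$, the ring $B$ is free over $R[x,Q]=N[x]$ with basis $1,y$. So $B$ is a free $N$-module with basis $x^iy^j$, where $i\geq0$ and $j\in\{0,1\}$.

Let $E$ be the fraction field of $N$. As $x=(Q-y^2)/\alpha$, we may regard $B$ as a subring of the polynomial ring $E[y]$. Write $\deg_E$ for the degree in this polynomial ring. The numbers $\deg_E(x^iy^j)=2i+j$ are pairwise distinct. Hence the elements of $B$ with $\deg_E$ at most $0$, $1$ and $2$ form the modules
\[
M_0=N,\qquad M_1=N\oplus Ny,\qquad M_2=N\oplus Ny\oplus Nx.
\]
In particular $B\cap E=N$, which proves (1).

If $B=N[f]$, then $\deg_Ef=1$, so $f\in M_1$ and $B=N[y]$. This is impossible, because the leading coefficient $-1/\alpha$ of $x\in E[y]$ is not in $N$. This proves (2).

For (3), extend $\eta$ to a $k[s]$-automorphism of $B[s]$, with inverse $\eta_{-s}$. It maps $N[s]$ onto itself. It therefore extends to an automorphism of $E(s)[y]$ that maps $E(s)$ onto itself, and such an automorphism preserves the degree in $y$. So $\eta$ maps each $M_i[s]$ onto itself. The quotients $M_1[s]/M_0[s]$ and $M_2[s]/M_1[s]$ are free of rank one over $N[s]$, whose group of units is $k^*$. Hence
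\[
\eta(y)\in uy+M_0[s],\qquad \eta(x)\in vx+M_1[s]\qquad\text{for some }u,v\in k^*.
\]
Reduce the identity $\eta(\alpha)\eta(x)+\eta(y)^2=\eta(Q)$ modulo $M_1[s]$. Both $\eta(\alpha)$ and $\eta(Q)$ lie in $N[s]$, and $y^2\equiv-\alpha x$, so we obtain $v\,\eta(\alpha)=u^2\alpha$. Thus $\eta(\alpha)$ does not involve $s$, which means that $\alpha$ is invariant. Each $z_i$ divides $\alpha$, and is invariant because $B^\eta$ is factorially closed.
\end{proof}

\begin{lemma}\label{lem:all}
Let $F\in\GA_n(k)$. If $K_i(F)=N$ for one index $i$, then $K_j(F)=N$ for all $j$.
\end{lemma}

\begin{proof}
Let $j\neq i$. By Lemma \ref{lem:K}(1) and Lemma \ref{lem:N}(3), the ring $K_j(F)$ contains $R$. If it were different from $N$, Theorem \ref{thm:intermediate} would give $B=R[\bar f_i,\bar f_j]$. Since $\bar f_j\in K_i(F)=N$, we would have $B=N[\bar f_i]$, contradicting Lemma \ref{lem:N}(2).
\end{proof}

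\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $\mathcal W$ be the set of automorphisms for which all the rings $K_i$ equal $N$. By Lemmas \ref{lem:K} and \ref{lem:all}, it is stable under composition on the left with permutations and with elements of $\mathcal P_n$. So it is stable under composition on the left with $\Gamma_n(k)$. The identity is not in $\mathcal W$, because $K_1(\mathrm{id})=R[y]$. Therefore $\mathcal W\cap\Gamma_n(k)=\emptyset$.

Suppose that $z_1\cdots z_mQ$ divides $\bar f_j$, and choose $i\neq j$. The ring $K_i(F)$ contains $\bar f_j$ and is factorially closed, so it contains $N$. Both rings have transcendence degree $n-1$, so they are equal by Lemma \ref{lem:N}(1). Lemma \ref{lem:all} gives $F\in\mathcal W$.
\end{proof}

\section{Applications to limits of tame automorphisms}\label{sec:applications}

\subsection{The question of Edo and Poloni}

We first construct a family over $\IZ$. Fix an integer $r\geq2$, and write $d=2r-1$, $z=z_1$ and $b=z_2\cdots z_m$, with $b=1$ if $m=1$. Define
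\begin{align*}
f&=ty+bz^d,\\
g&=t^2x+(d+1)tyz+dbz^{d+1}=t^2x+(d+1)zf-bz^{d+1}.
\end{align*}
Over $\IZ[t,t^{-1}]$ we have the triangular and elementary automorphisms
\[
\tau=(g,\ f,\ z,\ z_2,\ldots,z_m),\qquad
\rho=\Bigl(x,\ y,\ z+\frac{bx^d-d^dy^{d+1}}{t},\ z_2,\ldots,z_m\Bigr).
\]

\begin{lemma}\label{lem:family}
The automorphism $\sigma=\tau^{-1}\circ\rho\circ\tau$ lies in $\GA_n(\IZ[t])$. Its second component at $t=0$ is
\begin{equation}\label{eq:limit}
y-d^db^dz^{d^2-1}\bigl(dbz^{d-1}x-ry^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $h=(bg^d-d^df^{d+1})/t^2$. To expand the numerator in powers of $t$, we temporarily allow denominators. With $u=ty/(bz^d)$ and $v=t^2x/(dbz^{d+1})$, it equals
\[
d^db^{d+1}z^{d(d+1)}\Bigl[\Bigl(1+\frac{d+1}{d}u+v\Bigr)^d-(1+u)^{d+1}\Bigr].
\]
The terms of order $0$ and $1$ in $t$ cancel. Modulo $t^3$ the bracket is
\[
dv+\Bigl(\binom d2\frac{(d+1)^2}{d^2}-\binom{d+1}{2}\Bigr)u^2=dv-\frac rd\,u^2.
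\]
The numerator has integer coefficients, so $h$ is a polynomial over $\IZ[t]$, and
\begin{equation}\label{eq:h}
h\equiv(dbz^d)^{d-1}\bigl(dbz^{d-1}x-ry^2\bigr)\pmod t.
\end{equation}

Write $\sigma=(x',y',z',z_2,\ldots,z_m)$. The equation $\tau\circ\sigma=\rho\circ\tau$ says that $z'=z+th$ and that $f$ and $g$ are unchanged by $\sigma$. That is,
\[
t(y'-y)=-b\bigl((z')^d-z^d\bigr),\qquad
t^2(x'-x)=b\bigl((z')^{d+1}-z^{d+1}\bigr)-(d+1)(z'-z)f.
\]
The binomial formula gives
\begin{align*}
x'&=x-(d+1)yh+b\sum_{j=2}^{d+1}\binom{d+1}{j}t^{j-2}z^{d+1-j}h^j,\\
y'&=y-b\sum_{j=1}^{d}\binom dj t^{j-1}z^{d-j}h^j.
\end{align*}
So $\sigma$ has coefficients in $\IZ[t]$. The same is true of $\sigma^{-1}=\tau^{-1}\circ\rho^{-1}\circ\tau$, which is given by the same formulas with $-h$ in place of $h$. Finally $y'\equiv y-dbz^{d-1}h\pmod t$, and \eqref{eq:h} yields \eqref{eq:limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
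Take $r=2$ if $k$ has characteristic zero, and $r=p+1$ if it has characteristic $p$. In both cases $r$ and $d$ are nonzero in $k$. Let $\sigma\in\GA_n(k[t])$ be the image of the automorphism of Lemma \ref{lem:family}. Statement (1) holds by construction.

Let $\alpha=-(d/r)\,bz^{d-1}$, which is a nonzero multiple of $z_1\cdots z_m$. The leading form of \eqref{eq:limit} is
\[
r\,d^db^dz^{d^2-1}(\alpha x+y^2).
\]
It is divisible by $z_1\cdots z_m(\alpha x+y^2)$, so statement (2) follows from Theorem \ref{thm:criterion}.
\end{proof}

Taking $r=p+1$ and substituting $t=p$ in Lemma \ref{lem:family} gives an arithmetic version.

\begin{corollary}
For every prime $p$ and every $n\geq3$, some element of $\GA_n(\IZ)$ is tame over $\IZ[1/p]$ and has wild reduction modulo $p$.
\end{corollary}

\subsection{A question of Edo on the length}

In this section $k=\IC$, $n=3$ and $R=\IC[z]$. We grade $B$ by $\deg x=\deg y=1$ and $\deg z=0$. We will bound the length of an automorphism from below by the length of a continued fraction.

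A \emph{primitive form} is a polynomial $L=ux+vy$ with $u,v\in\IC[z]$ coprime. Two primitive forms are \emph{neighbours} if their determinant $uv'-u'v$ is constant, possibly zero. Let $\ell(L)=\ell(u,v)$ be the number of steps in the Euclidean algorithm for $v/u$. Thus $\ell(0,v)=0$, and for $u\neq0$ we have $\ell(u,v)=1+\ell(w,u)$, where $w$ is the remainder of $v$ on division by $u$.

\begin{theorem}\label{thm:bound}
Let $F\in\TA_3(\IC)$ have length $l$. If a primitive form $L$ is a component of $F$, then $\ell(L)\leq 2l+5$.
\end{theorem}

We deduce Theorem \ref{thm:length} from this bound, and then prove the bound.

\begin{proof}[Proof of Theorem \ref{thm:length}]
We may assume $l\geq0$. Define $\phi_0=0$, $\phi_1=1$ and $\phi_{j+1}=z\phi_j+\phi_{j-1}$. Fix $\nu>2l+5$, and set $u=\phi_\nu$, $v=\phi_{\nu+1}$ and $L=ux+vy$. Then $L$ is primitive and $\ell(L)=\nu$.

Choose $U,V\in\IC[z]$ with derivatives $u,v$, and let $\Phi(X,Y)$ be an irreducible polynomial with $\Phi(V,-U)=0$. Differentiating gives $v\,\Phi_X(V,-U)=u\,\Phi_Y(V,-U)$. As $u$ and $v$ are coprime,
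\[
\Phi_X(V,-U)=c_0u,\qquad \Phi_Y(V,-U)=c_0v
\]
for some $c_0\in\IC[z]$. The curve $\Phi=0$ has only finitely many singular points, so $c_0\neq0$. Put $c=Vc_0$, which is nonconstant.

Let $g=tx+V(z)$ and $f=ty-U(z)$, and define
\[
\tau=(g,f,z),\qquad\rho=(x,\ y,\ z+x\,\Phi(x,y)),\qquad\sigma=\tau^{-1}\circ\rho\circ\tau.
\]
By Taylor's formula, $h=g\,\Phi(g,f)/t$ is a polynomial over $\IC[t]$, and $h\equiv cL\pmod t$. Solving $\tau\circ\sigma=\rho\circ\tau$ gives
\[
\sigma=\Bigl(x-\frac{V(z+th)-V(z)}{t},\ \ y+\frac{U(z+th)-U(z)}{t},\ \ z+th\Bigr).
\]
The inverse is obtained by replacing $h$ with $-h$. Hence $\sigma\in\GA_3(\IC[t])$, the length of $\sigma_\lambda$ is at most three for $\lambda\neq0$, and
\[
\sigma_0=(x-vcL,\ y+ucL,\ z).
\]

This automorphism acts on $(x,y)$ by a matrix in $\SL_2(\IC[z])$. It is tame, because $\IC[z]$ is Euclidean and so this group is generated by elementary matrices. Its second component is the primitive form $L'=u^2c\,x+(1+uvc)\,y$, and
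\[
\frac{1+uvc}{u^2c}-\frac vu=\frac1{u^2c}.
\]
By Lemma \ref{lem:euclid}(2) below, $\ell(L')\geq\nu>2l+5$. Theorem \ref{thm:bound} shows that $\sigma_0$ has length greater than $l$.
\end{proof}

We need two classical properties of continued fractions. Here $\deg_z$ of a rational function is the degree of its numerator minus that of its denominator, and $\deg_z0=-\infty$.

\begin{lemma}\label{lem:euclid}
Let $L=ux+vy$ and $L'=u'x+v'y$ be primitive forms.
\begin{enumerate}
\item If they are neighbours, then $|\ell(L)-\ell(L')|\leq1$.
\item If $uu'\neq0$ and $\deg_z(v'/u'-v/u)<-2\deg_zu$, then $\ell(L')\geq\ell(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $\ell(L)$. When $uu'\neq0$, let $w$ and $w'$ be the remainders of $v$ by $u$ and of $v'$ by $u'$.

(1) If $u=0$, then $v\in\IC^*$, so $u'$ is constant; similarly with the roles exchanged. If $u$ and $u'$ are both constant, then $\ell(L)$ and $\ell(L')$ are at most one. In the remaining case $uu'$ is nonconstant, so $v'/u'-v/u$ has negative degree and the two divisions have the same quotient. Then $wx+uy$ and $w'x+u'y$ are neighbours, and induction applies.

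(2) Again the quotients agree, so $w'/u'-w/u=v'/u'-v/u$. If $w=0$, then $\ell(L)=1\leq\ell(L')$. Otherwise $\deg_z(w/u)\geq-2\deg_zu$, so $w'/u'$ is nonzero and has the same degree as $w/u$. Therefore
\[
\deg_z\Bigl(\frac{u'}{w'}-\frac uw\Bigr)<-2\deg_zu-2\deg_z\frac wu=-2\deg_zw,
\]
and induction applies to $wx+uy$ and $w'x+u'y$.
\end{proof}

We also use a theorem of Maubach \cite{Maubach}: if two commuting locally nilpotent derivations of $\IC[x,y,z]$ are linearly independent over this ring, then the intersection of their kernels is $\IC[q]$, where $q$ is a component of an automorphism.

\begin{lemma}\label{lem:forms}
Let $F\in\GA_3(\IC)$, and write $K_i=K_i(F)$.
\begin{enumerate}
\item Any two primitive forms in $K_i$ are neighbours.
\item If $K_i\neq K_j$, then there are primitive forms $L\in K_i$ and $L'\in K_j$ which are neighbours.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $L,L'\in K_i$ have nonconstant determinant, and let $\lambda$ be one of its roots. Some nonzero $\IC$-linear combination of $L$ and $L'$ is divisible by $z-\lambda$, so $z\in K_i$ by factorial closedness. But $z,L,L'$ are algebraically independent, while $K_i$ has transcendence degree two.

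(2) The maps $\bar\varepsilon^{(i)}$ and $\bar\varepsilon^{(j)}$ are the exponentials of commuting nonzero locally nilpotent derivations. These have different kernels, so they are linearly independent over $B$. Thus $K_i\cap K_j=\IC[q]$, with $q$ as in Maubach's theorem.

Suppose that $\deg q>0$. The ring $\IC[q]$ is graded, so it contains $\bar q$, and comparing degrees shows that $q-\bar q$ is constant. We may therefore take $q$ homogeneous. As a component of an automorphism, $q$ has no critical point. So $q\notin(x,y)^2$, that is, $\deg q=1$. It is also irreducible, hence primitive, and we take $L=L'=q$.

Suppose that $\deg q=0$. Then $z$ is algebraic over $\IC[q]$, so $K_i$ and $K_j$ both contain $R$. By Theorem \ref{thm:intermediate}, $B$ is generated over $R$ by the two homogeneous elements $\bar f_i,\bar f_j$ of positive degree. They must then form a basis of the degree one part $Rx\oplus Ry$. Take $L=\bar f_j$ and $L'=\bar f_i$.
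\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
We prove the following claim by induction on $e$. If $F$ is a product of permutations and $e$ triangular automorphisms, then every primitive form $L$ in any of the rings $K_i(F)$ satisfies $\ell(L)\leq2e+1$.

For $e=0$ the rings are $\IC[y,z]$, $\IC[x,z]$ and $\IC[x,y]$. Their primitive forms have constant coefficients, so the claim holds. Permutations do not change the set of rings, so it remains to pass from $F$ to $F'=\tau\circ F$ with $\tau$ triangular. By Lemma \ref{lem:K}(3), $K_1(F')=K_1(F)$, and the bound $2e+1$ holds in this ring.

Let $L''$ be a primitive form in a ring $K_j(F')\neq K_1(F')$. Lemma \ref{lem:forms}(2) gives neighbours $L\in K_1(F')$ and $L'\in K_j(F')$, and by Lemma \ref{lem:forms}(1) the form $L''$ is a neighbour of $L'$. Lemma \ref{lem:euclid}(1) gives $\ell(L'')\leq\ell(L)+2\leq2e+3$, which proves the claim.

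Finally, let $F$ have length $l$. Applying \eqref{eq:bruhat} to its affine factors and merging adjacent triangular factors, we may take $e=l+2$. A primitive form which is a component of $F$ is its own leading form, so it lies in one of the rings $K_i(F)$ by Lemma \ref{lem:K}(1). The claim gives the bound $2(l+2)+1=2l+5$.
\end{proof}

\end{document}
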